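\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\boldsymbol{\Sigma}^1_2}
\newcommand{\PPP}{\boldsymbol{\Pi}^1_1}
\newcommand{\free}{\mathrm{Free}}
\newcommand{\Diff}{\mathrm{Diff}}

\title{Borel conjugacy of subshifts and diffeomorphisms is a complete $\SSS$ equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37B10, 54H05, Secondary: 03E15, 37C15}
\keywords{Borel dynamical systems, Borel embeddings, subshifts, Toeplitz systems, diffeomorphisms, Borel reducibility}

\begin{document}

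\begin{abstract}
Borel embeddings into subshifts with strong mixing properties are governed by entropy. We prove that without such hypotheses the embedding problem is as complicated as its definition allows. Every $\SSS$ quasi-order is Borel reducible to Borel embeddability, and every $\SSS$ equivalence relation is Borel reducible to Borel conjugacy. This holds already for minimal subshifts of zero entropy, and for volume preserving $C^\infty$ diffeomorphisms of any closed manifold of dimension at least two. It also holds for free actions without invariant probability measures of any countably infinite group. In particular, this determines the position of conjugacy of Borel automorphisms under Borel reducibility, for which Gao and Clemens had given lower bounds.
\end{abstract}
\maketitle

\section{Introduction}\label{section: introduction}

When does one dynamical system admit an equivariant Borel embedding into another? For sufficiently mixing targets the answer is remarkably simple. Hochman \cite{Ho13,Ho19} proved that a free Borel $\Z$ system embeds into any mixing shift of finite type of larger entropy. Chandgotia and Meyerovitch \cite{CM} proved a result of this kind for a large class of $\Z^d$ systems, after discarding a set which is null for all invariant probability measures. Chandgotia and Unger \cite{CU} discard nothing. They show that a subshift with their property $F$ receives an equivariant Borel map from every free Borel $\Z^d$ system, and contains a Borel copy of the free part of every subshift of small enough entropy. In smooth dynamics, topologically mixing $C^\infty$ surface diffeomorphisms of positive entropy are classified up to Borel conjugacy by entropy and the numbers of periodic points; see \cite{BB,BCS} and \cite[Section 1.2]{Open}.

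These theorems suggest that Borel maps are flexible enough for there to be a general criterion, perhaps in terms of invariant measures and some further invariants. We prove that the opposite is true in the strongest possible sense. The existence of a Borel embedding is a $\SSS$ statement: there is a code for a map such that every point satisfies certain conditions. We show that \emph{every} $\SSS$ quasi-order is Borel reducible to Borel embeddability, and \emph{every} $\SSS$ equivalence relation to Borel conjugacy, within each of the following classes.

\begin{enumerate}
\item Subshifts of $\{0,1\}^\Z$ of zero entropy. The same examples work if embeddings are replaced by arbitrary equivariant Borel maps between the free parts, and if null sets may be discarded. (Section \ref{section: subshifts})
\item Toeplitz subshifts of zero entropy. These are minimal and have no periodic points. (Section \ref{section: minimal})
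\item Volume preserving $C^\infty$ diffeomorphisms of any closed manifold of dimension at least two. (Section \ref{section: smooth})
\item Systems which are invisible to ergodic theory. These include $\Z^d$ subshifts, $d\geq 2$, whose only invariant probability measure sits on a fixed point. They also include free Borel actions, with no invariant probability measure, of any given countably infinite group. (Section \ref{section: dark})
\end{enumerate}

Thus every analytic or coanalytic classification problem can be translated into the question of whether two minimal subshifts, or two area preserving maps of the sphere, are Borel conjugate. The converse translation is impossible. For comparison, topological conjugacy of subshifts is a countable Borel equivalence relation \cite{Cl09}. Isomorphism of ergodic transformations, including smooth ones, is analytic and not Borel \cite{FRW,FW}.

\subsection{Earlier work and context}
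Adams and Kechris \cite{AK} proved that Borel reducibility between countable Borel equivalence relations is a $\SSS$-complete set of pairs. They attached rigid ergodic systems to the fibres of a Borel set, which turns the problem into one about Borel uniformization. Gao \cite{Gao} and Clemens \cite{Cl07} carried this method over to Borel automorphisms, presented by Borel codes. Their work shows that conjugacy is $\SSS$-complete as a set of pairs, and that analytic equivalence relations and equality of Borel sets are reducible to it. Further $\SSS$-completeness theorems for sets appear in Borel combinatorics \cite{TV}.

Our results go further in two ways. First, completeness as an equivalence relation is much stronger than completeness as a set. An equivalence relation with just one nontrivial class can be a $\SSS$-complete set. To our knowledge the position of conjugacy under Borel reducibility was not known even for arbitrary Borel automorphisms. Second, our systems are compact, and can be taken minimal or smooth. One cannot simply pass to the closure of a Borel family of systems, since this adds exactly the fibres whose absence carries the information.

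Several ingredients have well known ancestors. The use of rigid fibres comes from \cite{AK}. Building transitivity into a coding by composing witnesses is an idea of Louveau and Rosendal \cite{LR} for analytic quasi-orders. The certificates of Section \ref{section: certificates} are an elementary substitute for pseudo-hierarchies \cite{Ha}. The passage to minimal subshifts is a version of a construction of Williams \cite{Wi}. The diffeomorphisms combine nested periodic discs, as in Bowen and Franks \cite{BF}, with fast approximation in the manner of Anosov and Katok \cite{AnK}.

\subsection{Plan of the paper and the ideas of the proofs}
The results are stated in Section \ref{section: main}, and Section \ref{section: preliminaries} sets up a rigid family of odometers $O_y$, indexed by labels $y\in 2^\N$. In Section \ref{section: certificates} we reduce an arbitrary $\SSS$ quasi-order to the existence of label preserving Borel maps between closed subsets of $2^\N\times\N^\N$.

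The remaining task is to place a copy of $O_y$ over each point $(y,u)$ of such a set, inside a compact system. We let $u$ control how quickly the finite factors of $O_y$ become visible. This does not change the Borel system over $(y,u)$. But when a coordinate of $u$ tends to infinity, only a finite factor survives in the limit, so compactness creates no new odometers. It does create other orbits, and we add compensating orbits which make their total independent of the closed set. Sections \ref{section: subshifts}--\ref{section: smooth} carry this out for subshifts, minimal subshifts and diffeomorphisms. Section \ref{section: dark} treats systems without invariant measures, and Section \ref{section: questions} lists some questions.

\section{Main results}\label{section: main}

\subsection{Notation}
A \emph{Borel $\Gamma$ system} is a Borel action of a countable group $\Gamma$ on a standard Borel space. When no group is mentioned, $\Gamma=\Z$. We write $\free(X)$ for the set of points with trivial stabiliser. An \emph{embedding} is an equivariant Borel injection. A \emph{conjugacy} is an equivariant Borel bijection, and we write $X\cong X'$ if one exists. A \emph{subshift} is a nonempty closed subset of $\mathcal A^{\Z^d}$, with $\mathcal A$ finite, invariant under the shift $\sigma$. The subshifts over a given alphabet form a Polish space under the Hausdorff metric. For a closed manifold $M$ with a volume form, $\Diff^\infty_{\mathrm{vol}}(M)$ is the Polish group of volume preserving $C^\infty$ diffeomorphisms.

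A set is $\SSS$ if it is a projection of a coanalytic set. A \emph{quasi-order} is a reflexive and transitive relation. A relation $Q$ is \emph{Borel reducible} to $Q'$ if there is a Borel map $f$ with $p\,Q\,q\iff f(p)\,Q'\,f(q)$. A $\SSS$ quasi-order is \emph{complete} if every $\SSS$ quasi-order on a standard Borel space is Borel reducible to it. Complete $\SSS$ equivalence relations are defined in the same way.

\subsection{Statements}
In the three theorems below, $\preceq$ is an arbitrary $\SSS$ quasi-order on a standard Borel space $I$.

\begin{thm}\label{theorem: main}
Let $\mathcal X$ be either of the following spaces.
\begin{enumerate}[(a)]
\item The space of subshifts of $\{0,1\}^\Z$.
\item $\Diff^\infty_{\mathrm{vol}}(M)$, where $M$ is a closed manifold of dimension at least two with a volume form.
\end{enumerate}
There is a Borel map $p\mapsto X_p$ from $I$ to the systems of zero topological entropy in $\mathcal X$ such that the following are equivalent for all $p,q\in I$.
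\begin{enumerate}
\item $p\preceq q$.
\item $X_p$ embeds into $X_q$.
\item There is an equivariant Borel map from $\free(X_p)$ to $\free(X_q)$.
\item There is an equivariant Borel map to $\free(X_q)$ from an invariant Borel subset of $\free(X_p)$ which has full measure for every invariant probability measure on $\free(X_p)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{theorem: minimal}
There is a Borel map $p\mapsto X_p$ from $I$ to the Toeplitz subshifts of zero entropy over four letters such that $p\preceq q$ if and only if $X_p$ embeds into $X_q$.
\end{thm}

\begin{thm}\label{theorem: dark}
In each of the following settings there are systems $X_p$, $p\in I$, for which conditions (1), (2) and (3) of Theorem \ref{theorem: main} are equivalent.
\begin{enumerate}[(a)]
\item $d\geq2$, and $X_p$ is a $\Z^d$ subshift over three letters, Borel in $p$, whose only invariant probability measure is a point mass.
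\item $\Gamma$ is any countably infinite group, $Z$ is a fixed free Borel $\Gamma$ system with no invariant probability measure, and the $X_p$ are invariant sets forming the sections of a Borel subset of $I\times Z$.
\end{enumerate}
\end{thm}

\begin{cor}\label{corollary: complete}
On each of the spaces of subshifts and diffeomorphisms above, Borel embeddability is a complete $\SSS$ quasi-order and Borel conjugacy is a complete $\SSS$ equivalence relation. In each space there is a single conjugacy class to which every $\SSS$ set is Borel reducible.
\end{cor}

\begin{proof}
Being a Borel code is a $\PPP$ condition. So is the assertion that a coded map sends $X$ into $X'$ and is equivariant and injective on $X$. Hence embeddability is $\SSS$. The usual proof of the Cantor--Schr\"oder--Bernstein theorem, applied to two embeddings, produces a conjugacy. So conjugacy is the same as bi-embeddability, and it too is $\SSS$. Completeness follows from the theorems, since equivalence relations are quasi-orders. For the last assertion, take a complete $\SSS$ set $A$ and use the equivalence relation whose only nontrivial class is $A$.
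\end{proof}

We may embed $I$ in $2^\N$ as a Borel set and extend $\preceq$ by equality. So from now on $I=2^\N$. The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are trivial.

\section{Preliminaries}\label{section: preliminaries}

We use standard facts from \cite{Ke}. In particular, a Borel injection has Borel image and Borel inverse, and all uncountable standard Borel spaces are isomorphic. For a standard Borel space $B$, the systems $B\times\Z$ and $B\times\Z/n$ carry the action $+1$ on the second coordinate.

\subsection{Nodes and trees}
A \emph{node} is a finite sequence $\tau=(a_1,\dots,a_n)$, $n\geq0$, of nonempty binary words, each a proper prefix of the next. If $n\geq1$, its \emph{parent} $\tau^-$ is obtained by deleting $a_n$, and we say that $\tau$ \emph{ends in} $a_n$. Exactly $2^{|a|-1}$ nodes end in a given word $a$. A \emph{tree of nodes} is a set $T$ of nodes which contains the empty node and is closed under taking parents.

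Let $\Omega$ be the space of infinite sequences $\omega=(a_1,a_2,\dots)$ of the same kind, with the product of the discrete topologies. Let $[T]$ be the set of $\omega\in\Omega$ all of whose initial segments $\omega|n$ lie in $T$. The \emph{label} of $\omega$ is $y(\omega)=\bigcup_n a_n\in2^\N$. Recording the label and the increments of the lengths $|a_n|$ gives a homeomorphism
\begin{equation}\label{equation: omega}
\Omega\longrightarrow 2^\N\times\N^\N .
\end{equation}

\subsection{Odometers}
Assign distinct primes $r_a>2^{|a|+1}$ to the nonempty binary words $a$. Sections \ref{section: minimal} and \ref{section: smooth} will each make a particular choice of these primes; elsewhere any choice works. For a node $\tau$ ending in $a$, put
\[
P(\tau)=\prod_{k=1}^{|a|}r_{a|k},\qquad R(\tau)=P(\tau)/P(\tau^-),
\]
with $P(\emptyset)=1$. The number $P(\tau)$ determines $a$. For $y\in2^\N$ let
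\[
O_y=\prod_{k\geq1}\Z/r_{y|k},
\]
with the action $\theta\mapsto\theta+1$. For every $\omega$ with label $y$, this odometer is the inverse limit of the groups $\Z/P(\omega|n)$. Its only invariant probability measure is Haar measure. Its eigenvalues are roots of unity, and for a prime $r$ the number $e^{2\pi i/r}$ is an eigenvalue exactly when $r=r_{y|k}$ for some $k$.

A \emph{labelled space} is a standard Borel space $B$ with a Borel map $y\colon B\to2^\N$. It defines the Borel system
\[
O(B)=\{(b,\theta):b\in B,\ \theta\in O_{y(b)}\}.
\]
A label preserving Borel injection $B\to B'$ induces an embedding $O(B)\to O(B')$. We need a converse. Call a Borel system $J$ \emph{inert} if no $O_y$ has an equivariant Borel map to $J$ defined almost everywhere. Systems without invariant probability measures are inert. By ergodicity, so are countable disjoint unions of inert systems.

\begin{lemma}\label{lemma: rigidity}
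Let $B,B'$ be labelled spaces and let $J$ be inert. Suppose that $\phi$ is an equivariant Borel map to $O(B')\sqcup J$, defined on an invariant Borel subset of $O(B)$ which has full Haar measure in every fibre. Then there is a label preserving Borel map $B\to B'$.
\end{lemma}

\begin{proof}
Fix $b\in B$. By ergodicity and inertness, $\phi(b,\theta)\in O(B')$ for almost every $\theta$. Its $B'$ coordinate is invariant, so it is almost everywhere equal to a constant $F(b)$. For Borel $A\subseteq B'$, we have $F(b)\in A$ exactly when $\{\theta:\phi(b,\theta)\in O(A)\}$ has measure one. This is a Borel condition on $b$ by \cite[17.25]{Ke}, so $F$ is Borel.

Pulling back eigenfunctions shows that every eigenvalue of $O_{y(F(b))}$ is an eigenvalue of $O_{y(b)}$. Hence every prefix of $y(F(b))$ is a prefix of $y(b)$, and the labels agree.
\end{proof}

\section{Borel maps between closed sets}\label{section: certificates}

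This section contains all of the descriptive set theory that we need.

\begin{prop}\label{proposition: trees}
Let $\preceq$ be a $\SSS$ quasi-order on $2^\N$. There is a continuous map $p\mapsto T_p$ from $2^\N$ to trees of nodes, with $[T_p]\neq\emptyset$, such that:
\begin{enumerate}
\item if $p\preceq q$, there is a label preserving Borel injection $[T_p]\to[T_q]$;
\item if there is a label preserving Borel map $[T_p]\to[T_q]$, then $p\preceq q$.
\end{enumerate}
\end{prop}

The relation $p\preceq q$ says that some tree in a family is well-founded. We first find a Borel stand-in for well-foundedness. In the rest of this section, trees $S$ and $c$ are nonempty trees on $\N$.

Fix a Borel surjection $z\mapsto(c_z,\lambda_z)$ from $2^\N$ onto the pairs consisting of a tree and a function $\N^{<\N}\to\N$. When $c_z$ is well-founded, define $C^z_t\subseteq2^\N$ by recursion on $t\in c_z$:
\[
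C^z_t=\{x:x(\lambda_z(t))=1\}\ \text{ if $t$ is terminal},\qquad
C^z_t=2^\N\setminus\bigcup_{t'\text{ a child of }t}C^z_{t'}\ \text{ otherwise}.
\]
The sets $C^z_\emptyset$ include the sets $\{x:x(k)=1\}$ and are closed under complements of countable unions. So every Borel subset of $2^\N$ is $C^z_\emptyset$ for some $z$ with $c_z$ well-founded.

\begin{defn}
Let $S$ be a tree and $z\in2^\N$. A \emph{certificate} for $(S,z)$ is a pair $V=(V_0,V_1)$ of subsets of $S\times c_z$ satisfying the following for all $(s,t)\in S\times c_z$. Here $s'$ ranges over the children of $s$ in $S$, and $t'$ over the children of $t$ in $c_z$.
\begin{enumerate}
\item If $t$ is terminal, then $(s,t)\in V_i\iff z(\lambda_z(t))=i$.
\item If $t$ is not terminal, then
\[
(s,t)\in V_0\iff\exists t'\,\exists s'\ (s',t')\in V_1,\qquad
(s,t)\in V_1\iff\forall t'\,\exists s'\ (s',t')\in V_0.
\]
\end{enumerate}
\end{defn}

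Being a certificate is a Borel condition on $(S,z,V)$. One may think of $V$ as an attempt to decide whether $z\in C^z_\emptyset$, with $S$ as a clock.

\begin{lemma}\label{lemma: certificates}
\begin{enumerate}
\item If $S$ is well-founded, then $(S,z)$ has a unique certificate for every $z$, and it is a Borel function of $z$.
\item Let $c_z$ be well-founded and let $V$ be a certificate for $(S,z)$. If $(\emptyset,\emptyset)\in V_1$, then $z\in C^z_\emptyset$. If $S$ is ill-founded, the converse holds as well.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the conditions define $V$ by recursion on $s$. Induction on the rank of $s$ shows that $\{z:(s,t)\in V_i\}$ is Borel for all $t$ and $i$.

For (2), induction on $t$ gives, for all $s\in S$,
\[
(s,t)\in V_1\Longrightarrow z\in C^z_t,\qquad (s,t)\in V_0\Longrightarrow z\notin C^z_t .
\]
Suppose that $S$ has an infinite branch. We show by induction on $t$ that both implications reverse for all $s$ on this branch. This is clear for terminal $t$. Otherwise let $s'$ be the child of $s$ on the branch. If $z\notin C^z_t$, then $z\in C^z_{t'}$ for some $t'$, so $(s',t')\in V_1$ and $(s,t)\in V_0$. If $z\in C^z_t$, then $z\notin C^z_{t'}$ for all $t'$, so $(s',t')\in V_0$ for all $t'$ and $(s,t)\in V_1$.
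\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition: trees}]
By the normal form for coanalytic sets, there is a Borel map $(p,q,w)\mapsto S(p,q,w)$ from $(2^\N)^3$ to trees such that
\[
p\preceq q\iff\exists w\ \bigl(S(p,q,w)\text{ is well-founded}\bigr).
\]
Fix a homeomorphism $\langle\cdot,\cdot\rangle\colon2^\N\times2^\N\to2^\N$. A \emph{chain} of length $n\geq0$ is a tuple
\[
\bigl(z,\ q_0,\ (q_1,w_1,V^1),\ \dots,\ (q_n,w_n,V^n)\bigr)
\]
in which $V^i$ is a certificate for $(S(q_{i-1},q_i,w_i),z)$ for each $i$. Its \emph{label} is $\langle q_0,z\rangle$ and its \emph{end} is $q_n$. We do not require these trees to be well-founded. Therefore the chains form a Borel subset $\mathcal C$ of a Polish space on which label and end are continuous. Let $\mathcal C_p$ be the set of chains with end $p$. It contains the chains $(z,p)$ of length zero. We first prove (1) and (2) for the labelled spaces $\mathcal C_p$.

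Suppose that $p\preceq q$, and fix $w$ with $S(p,q,w)$ well-founded. Let $V(z)$ be the certificate given by Lemma \ref{lemma: certificates}(1). Appending $(q,w,V(z))$ to a chain is a label preserving Borel injection $\mathcal C_p\to\mathcal C_q$.

Now suppose that $F\colon\mathcal C_p\to\mathcal C_q$ is a label preserving Borel map and that $p\not\preceq q$. For each $z$, the chain $F(z,p)$ has first entry $z$, has $q_0=p$, and has end $q$. As $\preceq$ is reflexive and transitive, this chain has positive length and at least one of its trees $S(q_{i-1},q_i,w_i)$ is ill-founded. Let
\[
D=\{z:\text{no certificate $V^i$ in the chain $F(z,p)$ has }(\emptyset,\emptyset)\in V^i_1\}.
\]
This set is Borel, so $D=C^z_\emptyset$ for some $z$ with $c_z$ well-founded. For this $z$, Lemma \ref{lemma: certificates}(2) says that $z\in C^z_\emptyset$ if and only if some $V^i_1$ contains $(\emptyset,\emptyset)$. That is, $z\in D$ if and only if $z\notin D$, a contradiction.

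It remains to pass to trees of nodes. By \cite[13.7]{Ke} there are a closed set $E\subseteq\N^\N$ and a continuous bijection $g\colon E\to\mathcal C$. The set
\[
K=\{(\mathrm{end}(g(u)),\ \mathrm{label}(g(u)),\ u):u\in E\}
\]
is closed in $2^\N\times2^\N\times\N^\N$, which we identify with $2^\N\times\Omega$ by \eqref{equation: omega}. Its section $K_p$ is in label preserving Borel bijection with $\mathcal C_p$. Put a node $\tau$ with $n$ entries in $T_p$ if there is $(p',\omega)\in K$ with $p'|n=p|n$ and $\omega|n=\tau$. Then $T_p$ is a tree of nodes depending continuously on $p$, and $[T_p]=K_p$ because $K$ is closed.
\end{proof}

We keep the notation $T_p$ for the rest of the paper.

\section{Subshifts}\label{section: subshifts}

In this section we prove Theorem \ref{theorem: main}(a). Let $e_n\in\{0,1\}$ be the parity of $n$. Given $\omega\in\Omega$ and $\theta\in O_{y(\omega)}$, consider the arithmetic progressions
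\[
H_n=\{i\in\Z:\theta+i\equiv0 \bmod P(\omega|n)\},\qquad \Z=H_0\supset H_1\supset\cdots.
\]
We say that $x\in\{0,1\}^\Z$ \emph{follows} $(\omega,\theta)$ if $x_i=e_n$ for all $n\geq1$ and $i\in H_{n-1}\setminus H_n$. If $\theta\notin\Z$, this determines $x$. If $\theta\in\Z$, the symbol at the single site $-\theta$ is free.

Similarly, a node $\tau$ with $n$ entries and an element $\theta\in\Z/P(\tau)$ define progressions $H_0\supset\dots\supset H_n$. We say that $x$ \emph{follows} $(\tau,\theta)$ if $x_i=e_k$ on $H_{k-1}\setminus H_k$ for $1\leq k\leq n$, and $x_i=e_{n+1}$ on $H_n$ with at most one exception.

For a tree of nodes $T$, let $Y(T)$ be the set of points which follow some $(\omega,\theta)$ with $\omega\in[T]$ or some $(\tau,\theta)$ with $\tau\in T$.

\begin{lemma}\label{lemma: Y}
$Y(T)$ is a subshift, and
\[
Y(T)\cong O([T])\ \sqcup\ ([T]\times\Z)\ \sqcup\ \bigsqcup_{\tau\in T}\bigl(\Z/P(\tau)\sqcup\Z\bigr).
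\]
\end{lemma}

\begin{proof}
Shifting $x$ adds $1$ to $\theta$, so $Y(T)$ is invariant. We claim that $x$ determines the pair which it follows. Suppose that $H_n$ is known, and let $D_n=\{i\in H_n:x_i\neq e_{n+1}\}$. If the sequence of progressions stops at $H_n$, then $|D_n|\leq1$. Otherwise $D_n\subseteq H_{n+1}$, and $D_n$ contains two consecutive elements of $H_{n+1}$, because each progression has index at least $5$ in the previous one. In this case $H_{n+1}$ is the smallest progression containing $D_n$. So $x$ determines all the progressions. Their differences determine the words $a_n$, and their positions determine $\theta$.

The decomposition follows. Among the points following infinite sequences, those with a $1$ at the free site give $[T]\times\Z$, and the others give $O([T])$. Each $\tau\in T$ contributes one orbit of size $P(\tau)$, and one infinite orbit consisting of the points with an exception.

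To see that $Y(T)$ is closed, let $x^k\to x$, where $x^k$ follows $(\omega^k,\theta^k)$ and $\omega^k$ is finite or infinite. Only finitely many nodes have a given value of $P$. So after passing to a subsequence we are in one of two cases.
\begin{enumerate}
\item For every $n$, both $\omega^k|n$ and $H^k_n$ are defined and constant for large $k$. Then $\omega^k$ converges to some $\omega\in[T]$, and $x$ follows $(\omega,\theta)$ for some $\theta$.
\item For some $n$, the node $\tau=\omega^k|n$ and the progression $H_n=H^k_n$ do not depend on $k$. Moreover, either $\omega^k=\tau$ for all $k$, or the difference of $H^k_{n+1}$ tends to infinity. Either way, $x=e_{n+1}$ on $H_n$ with at most one exception, so $x$ follows $(\tau,\theta)$ for some $\theta$. \qedhere
\end{enumerate}
\end{proof}

The periodic points of $Y(T)$ remember too much about $T$, so we compensate for the missing ones. For each word $a$, number the nodes $\tau$ ending in $a$ by $j(\tau)=1,\dots,2^{|a|-1}$. Then $j(\tau)<P(\tau)/4$. Let $K(T)$ consist of all points with at most two $1$'s, together with the orbit of the indicator function of $\{0,j(\tau)\}+P(\tau)\Z$ for each node $\tau\notin T$.

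These periodic orbits are distinct, and the one for $\tau$ has size $P(\tau)$. A limit of points from distinct such orbits has at most two $1$'s, so $K(T)$ is a subshift. Every point of $K(T)$ contains the word $00$, and no point of $Y(T)$ does. Thus $X(T)=Y(T)\cup K(T)$ is a subshift with
\begin{equation}\label{equation: X}
X(T)\cong O([T])\ \sqcup\ ([T]\times\Z)\ \sqcup\ (\N\times\Z)\ \sqcup\ \Pi .
\end{equation}
Here $\Pi$ consists of a fixed point and one orbit of size $P(\tau)$ for every node $\tau$. In particular $\Pi$ does not depend on $T$.

\begin{proof}[Proof of Theorem \ref{theorem: main}(a)]
Let $X_p=X(T_p)$. The subshift $X(T)$ is the closure of the union of $K(T)$ and the points following nodes of $T$. Hence the set of $T$ for which $X(T)$ meets a given cylinder is open, and $p\mapsto X_p$ is Borel. By \eqref{equation: X}, every ergodic measure is periodic or is the Haar measure of an odometer. So $X_p$ has zero entropy by the variational principle.

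If $p\preceq q$, the injection of Proposition \ref{proposition: trees}(1) embeds the first two terms of \eqref{equation: X} for $T_p$ into those for $T_q$, and the other two terms agree. This proves (1)$\Rightarrow$(2). Finally, $\free(X_q)$ is the disjoint union of $O([T_q])$ and an inert system. So (4)$\Rightarrow$(1) follows from Lemma \ref{lemma: rigidity} and Proposition \ref{proposition: trees}(2).
\end{proof}

\section{Minimal subshifts}\label{section: minimal}

A sequence is \emph{Toeplitz} if each of its symbols repeats along an arithmetic progression. Its orbit closure is then minimal. We associate to each subshift $Y\subseteq\{0,1\}^\Z$ a Toeplitz subshift $\widehat Y$ whose Borel structure depends only on that of $Y$.

\subsection{The construction}
Enumerate the nonempty binary words as $a^1,a^2,\dots$ and put $h_0=L_0=1$. At step $n\geq1$ choose, in this order:
\begin{enumerate}
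\item a new prime $r_{a^n}>\max(h_{n-1},2^{|a^n|+1})$;
\item a multiple $f_n\geq2^{h_{n-1}}$ of $r_{a^1}\cdots r_{a^n}$;
\item a power of two $N_n>2^nf_n$.
\end{enumerate}
Put $L_n=L_{n-1}N_n$ and $h_n=h_{n-1}(N_n-f_n)$.

Let $G$ be the $2$-adic integers, with the action $g\mapsto g+1$. Each $g\in G$ has an expansion $\sum_{n\geq1}d_nL_{n-1}$ with $0\leq d_n<N_n$. Call the digit $d_n$ \emph{high} if $d_n\geq N_n-f_n$. The set $C$ of elements with no high digit is closed and has Haar measure $\prod_n(1-f_n/N_n)>0$. An \emph{$n$-hole} is an integer in $[0,L_n)$ with no high digit; there are $h_n$ of them. Let $m_n(g)\in[0,L_n)$ be the residue of $g$, and let $\kappa_n(g)$ be the number of $n$-holes smaller than $m_n(g)$.

Let $Y\subseteq\{0,1\}^\Z$ be a subshift. Assign to the $f_n$ high values $d$ of the $n$th digit words $u_{n,d}$ of $Y$ of length $h_{n-1}$, by listing all such words lexicographically and repeating the last one as needed. If $g\notin C$ has first high digit $d_n$, let $\beta(g)$ be the letter of $u_{n,d_n}$ in position $\kappa_{n-1}(g)$, counting from $0$. For $g\neq0$, let $\pi(g)$ be the parity of the $2$-adic valuation of $g$. Both functions are locally constant on their open domains.

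Let $g^*$ have digits $N_n-f_n$. Then $g^*\notin\Z$, and $g^*+i$ has the same digits as $g^*$ from some point on. Hence
\[
z_i=\bigl(\beta(g^*+i),\ \pi(g^*+i)\bigr),\qquad i\in\Z,
\]
defines a Toeplitz sequence. Let $\widehat Y$ be its orbit closure, which is a Borel function of $Y$. The second layer is a period doubling sequence, so $\sigma^iz\mapsto g^*+i$ extends to a continuous factor map $\widehat Y\to G$. For $g\in G$ put $H(g)=\{i\in\Z:g+i\in C\}$.

\begin{lemma}\label{lemma: fibres}
Let $g\notin\Z$. A sequence lies in the fibre of $\widehat Y$ over $g$ if and only if:
\begin{enumerate}
\item its second layer is $\pi(g+i)$ for all $i$, and its first layer is $\beta(g+i)$ for $i\notin H(g)$;
\item its first layer, read along $H(g)$ from left to right, has all its finite subwords in the language of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite interval $W\subset\Z$. For large $n$ we have $m_n(g)+W\subset(0,L_n)$, and $m_n(g)+i$ is an $n$-hole for $i\in W$ exactly when $i\in H(g)$. Consider any $g'\in g^*+\Z$ congruent to $g$ modulo $L_n$. The corresponding shift of $z$ satisfies (1) on $W$.

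The elements $g'+i$, $i\in W$, share all digits after the $n$th. So those with $i\in H(g)$ have the same first high digit $d_m$, with $m>n$, and their residues modulo $L_{m-1}$ are consecutive $(m-1)$-holes. Thus $\beta(g'+i)$, $i\in W\cap H(g)$, is a subword of $u_{m,d_m}$. This proves necessity.

Conversely, $g^*+\Z$ is dense, so we can choose $g'$ with any prescribed high digit $d_{n+1}$. Every word of $Y$ of length $h_n$ is some $u_{n+1,d}$. Hence every word of $Y$ of length $|W\cap H(g)|$ can be made to appear on $W\cap H(g)$. Letting $W$ and $n$ grow proves sufficiency.
\end{proof}

If $H(g)$ has a least element $i$, then all digits of $g+i$ are zero, since otherwise we could decrease one. Similarly, if $H(g)$ has a greatest element $i$, then $g+i$ is the point $g^\circ$ with digits $N_n-f_n-1$. Remove the orbits of $0$ and $g^\circ$ from $G$. The remainder splits into the set $G_0$ where $H(g)$ is empty and the set $G_1$ where $H(g)$ is unbounded in both directions. By ergodicity, $G_1$ has full Haar measure.

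For a Borel system $(Y,\sigma)$, let $G_1\ltimes Y$ be the skew product
\[
(g,x)\mapsto\bigl(g+1,\ \sigma^{1_C(g)}x\bigr).
\]
Suppose that the subshift $Y$ contains an infinite minimal subshift. Then the fibre over $g^\circ$ is uncountable, as it consists of the left infinite sequences of $Y$. So the part of $\widehat Y$ over the two removed orbits is conjugate to $\R\times\Z$. Lemma \ref{lemma: fibres} now gives
\begin{equation}\label{equation: hat}
\widehat Y\cong G_0\ \sqcup\ (G_1\ltimes Y)\ \sqcup\ (\R\times\Z).
\end{equation}

\subsection{Untwisting the odometers}

\begin{lemma}\label{lemma: untwist}
For every labelled space $B$ we have $G_1\ltimes O(B)\cong G_1\times O(B)$, by a conjugacy preserving the coordinates in $G_1$ and $B$. Likewise $G_1\ltimes\Z/P(\tau)\cong G_1\times\Z/P(\tau)$ for every node $\tau$.
\end{lemma}

\begin{proof}
It suffices to treat one coordinate $\Z/r$ at a time, where $r=r_{a^k}$. Since $0<h_{k-1}<r$ and $L_{k-1}$ is a power of two, there is a nonzero $c\in\Z/r$ with $h_{k-1}\equiv cL_{k-1}$. As $r$ divides $f_n$ for $n\geq k$, we have $h_n\equiv cL_n$ for all $n\geq k-1$.

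For $g\in G_1$, only finitely many digits are high. So for large $n$,
\[
m_n(g)=m_{n-1}(g)+d_nL_{n-1},\qquad\kappa_n(g)=\kappa_{n-1}(g)+d_nh_{n-1}.
\]
Therefore $\kappa_n(g)-c\,m_n(g)$ is eventually constant modulo $r$. Call its limit $v(g)$. For large $n$ we also have $m_n(g+1)=m_n(g)+1$ and $\kappa_n(g+1)=\kappa_n(g)+1_C(g)$. Thus $v(g+1)-v(g)=1_C(g)-c$. The map $(g,\theta)\mapsto(g,c^{-1}(\theta-v(g)))$ is the required conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: minimal}]
Let $X_p=\widehat{X(T_p)}$. Since $[T_p]\neq\emptyset$, the subshift $X(T_p)$ contains an aperiodic Toeplitz sequence, so \eqref{equation: hat} applies. If $p\preceq q$, then $X(T_p)$ embeds into $X(T_q)$, and so $X_p$ embeds into $X_q$.

Every invariant probability measure on $X_q$ projects to Haar measure on $G$, so it lives on $G_1\ltimes X(T_q)$. A system $G_1\ltimes(B\times\Z)$ has no invariant probability measure, because its last coordinate tends to infinity along every orbit. By \eqref{equation: X} and Lemma \ref{lemma: untwist}, each ergodic measure on $X_q$ therefore lives either on $G_1\times O_{y(\omega')}$ for a single $\omega'\in[T_q]$, or on $G_1\times\Z/P$ with $P$ odd. In both cases it is the product of the Haar measures, because the orders involved are coprime. In particular $X_q$ has zero entropy.

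Let $\phi\colon X_p\to X_q$ be an embedding. For $\omega\in[T_p]$, it carries the ergodic system $G_1\times O_{y(\omega)}$ isomorphically onto one of the systems just listed. The odd primes $r$ for which $e^{2\pi i/r}$ is an eigenvalue are exactly the $r_{y(\omega)|k}$. There are infinitely many of them, so the image is $G_1\times O_{y(\omega')}$ with $y(\omega')=y(\omega)$. The map $\omega\mapsto\omega'$ is Borel, as in Lemma \ref{lemma: rigidity}. By Proposition \ref{proposition: trees}(2), $p\preceq q$.
\end{proof}

\section{Diffeomorphisms}\label{section: smooth}

We now prove Theorem \ref{theorem: main}(b). Let $m=\dim M$. We work in a closed ball $D_\emptyset\subset\mathbb C\times\R^{m-2}$, inside a chart in which the volume is Lebesgue measure. All our maps are the identity outside $D_\emptyset$.

\subsection{Twists}
A ball $D$ with centre $(z_0,t_0)$ has cylindrical coordinates $(\xi,\varphi)$ off its axis, where $\xi=(|z-z_0|,t-t_0)\in\R^{m-1}$, and $\varphi\in\R/\Z$ is the argument of $z-z_0$ divided by $2\pi$. A \emph{tube} in $D$ is a set $A=\{|\xi-\xi_0|\leq\delta\}$ which lies in the interior of $D$ and misses the axis. Its \emph{core} is $\{|\xi-\xi_0|<\delta/2\}$.

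Fix a smooth function $\alpha\colon\R^{m-1}\to[0,1]$ which vanishes outside the unit ball and equals $1$ on the ball of radius $1/2$. For an integer $R\geq1$, the \emph{$R$-twist} of $A$ is
\[
(\xi,\varphi)\mapsto\Bigl(\xi,\ \varphi+\tfrac1R\,\alpha\bigl(\tfrac{\xi-\xi_0}{\delta}\bigr)\Bigr).
\]
It preserves volume, is supported in $A$, and is a rigid rotation of order $R$ on the core. For fixed $A$ it tends to the identity in $C^\infty$ as $R\to\infty$.

\subsection{The construction}
We enlarge the tree of all nodes to a rooted tree $\mathcal N$, and attach an integer $R_\nu$ to each vertex $\nu$ other than the root $\emptyset$. The vertices are as follows.
\begin{enumerate}
\item Each nonempty node $\tau$ is a child of $\tau^-$, with $R_\tau=R(\tau)$.
\item For each node $\tau$ there is a child $\tau^*$ of the root, with $R_{\tau^*}=P(\tau)$.
\item For each nonempty node $\tau$ there is a child $\tau'$ of $(\tau^-)^*$, with $R_{\tau'}=R(\tau)$.
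\end{enumerate}
Let $P_\nu$ be the product of these integers along the path from the root to $\nu$. Thus $P_\tau=P_{\tau^*}=P(\tau)$. The new vertices play the role of the compensating orbits in Section \ref{section: subshifts}.

For each vertex $\nu$ other than the root, we choose a tube $A_\nu$ in the ball of its parent, and let $h_\nu$ be its $R_\nu$-twist. We also choose a closed ball $D_\nu$ in the core of $A_\nu$ whose $R_\nu$ images under powers of $h_\nu$ are disjoint. Tubes of siblings are to be disjoint.

These choices are made together with the choice of the primes. Fix a complete compatible metric on $\Diff^\infty_{\mathrm{vol}}(M)$. First treat $\emptyset^*$. Then go through the nonempty words in order of increasing length. At the $k$th word $a$, treat the finitely many vertices $\tau,\tau^*,\tau'$ with $\tau$ ending in $a$. Their parents already have balls. Proceed in three steps.
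\begin{enumerate}
\item Choose their tubes. There is room, since only finitely many tubes have been used so far.
\item Choose a new prime $r_a>2^{|a|+1}$. This determines their integers $R_\nu$, each of which is a multiple of $r_a$. Take $r_a$ so large that $g\circ h$ is within $2^{-k}$ of $g$ whenever $g$ is a product of distinct earlier twists and $h$ is a product of distinct new twists.
\item Choose their balls $D_\nu$, with radii less than $2^{-k}$.
\end{enumerate}
For any set of vertices, form the product of their twists with earlier ones on the left. By step (2) this product converges in $\Diff^\infty_{\mathrm{vol}}(M)$, and it depends continuously on the set. For a tree of nodes $T$, let $f_T$ be the product over the non-root vertices of the subtree
\[
\mathcal N(T)=T\ \cup\ \{\tau^*:\tau\text{ is a node}\}\ \cup\ \{\tau':\tau\notin T\}.
\]

\subsection{The orbits}
The \emph{tower of height $P$} over a system $(Z,g)$ is $Z\times\Z/P$ with the map which adds $1$ to the second coordinate, and applies $g$ to the first coordinate when the second is $0$. Let $J(P,R)$ be the tower of height $P$ over
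\[
\{(\xi,\varphi)\in\R^{m-1}\times\R/\Z:\alpha(\xi)\notin\mathbb Q\},\qquad(\xi,\varphi)\mapsto(\xi,\varphi+\alpha(\xi)/R).
\]
This system is inert. Indeed, suppose that $O_y$ maps to it. Then $\xi$ is almost everywhere constant. So $e^{2\pi i\varphi}$ pulls back to an eigenfunction of $\theta\mapsto\theta+P$ whose eigenvalue is not a root of unity, and there is no such eigenfunction.

\begin{lemma}\label{lemma: smooth}
There is a Borel system $J$, independent of $T$ and with $\free(J)$ inert, such that $(M,f_T)\cong O([T])\sqcup J$.
\end{lemma}

\begin{proof}
All vertices in this proof belong to $\mathcal N(T)$. Let $g_\nu$ be the product of the twists of the strict descendants of $\nu$, so that $g_\emptyset=f_T$. The map $g_\nu$ is the identity outside the tubes of the children of $\nu$. On the tube $A_\mu$ of a child $\mu$ it equals $h_\mu\circ g_\mu$. Both statements hold for finite products and pass to the limit.

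Let $E_\mu$ be the union of the $R_\mu$ balls $h_\mu^i(D_\mu)$. Since $g_\mu$ is supported in $D_\mu$, we have $g_\nu=h_\mu$ on the invariant set $A_\mu\setminus E_\mu$. On $E_\mu$, the rigid maps $(x,i)\mapsto h_\mu^i(x)$ identify $g_\nu$ with the tower of height $R_\mu$ over $(D_\mu,g_\mu)$.

By induction, $W_\nu=\bigcup_jf_T^j(D_\nu)$ is the tower of height $P_\nu$ over $(D_\nu,g_\nu)$, and its levels are disjoint balls congruent to $D_\nu$. The sets $W_\mu$, for the children $\mu$ of $\nu$, are disjoint subsets of $W_\nu$. Consider a point of $W_\nu$ lying in none of them. Either it is periodic, or it lies in the tower over a circle on which some $h_\mu$ is an irrational rotation. These circles avoid the core of $A_\mu$, and hence avoid $E_\mu$. So the aperiodic points of this kind form one copy of $J(P_\nu,R_\mu)$ for each child $\mu$.

A point lying in infinitely many $W_\nu$ determines an infinite branch of $\mathcal N(T)$, that is, an element $\omega\in[T]$. Its levels in the towers $W_{\omega|n}$ determine an element $\theta\in O_{y(\omega)}$. Conversely, each such pair $(\omega,\theta)$ gives a nested sequence of closed balls with radii tending to zero, and hence exactly one point. These points therefore form a copy of $O([T])$.

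For each nonempty node $\tau$, exactly one of $\tau$ and $\tau'$ belongs to $\mathcal N(T)$. Either one contributes $J(P(\tau^-),R(\tau))$. Consequently
\[
\free(M,f_T)\cong O([T])\ \sqcup\ \bigsqcup_{\tau\neq\emptyset}J(P(\tau^-),R(\tau))\ \sqcup\ \bigsqcup_\tau J(1,P(\tau)).
\]

Finally, $h_{\emptyset^*}$ is a $1$-twist. For each $n\geq2$ it rotates some circle outside its core by $1/n$, and $f_T=h_{\emptyset^*}$ on that circle. There are also uncountably many fixed points. So for each $n\geq1$ the points of least period $n$ form an uncountable Borel set, which is conjugate to $\R\times\Z/n$. Thus the periodic part does not depend on $T$ either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}(b)]
Let $X_p=(M,f_{T_p})$, which depends continuously on $p$. Every ergodic measure is supported on a periodic orbit, an odometer, or a finite tower over a circle rotation. So the entropy is zero. The implication (1)$\Rightarrow$(2) follows from Lemma \ref{lemma: smooth} and Proposition \ref{proposition: trees}(1). The implication (4)$\Rightarrow$(1) follows from Lemmas \ref{lemma: smooth} and \ref{lemma: rigidity} and Proposition \ref{proposition: trees}(2).
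\end{proof}

\section{Systems without invariant measures}\label{section: dark}

\begin{proof}[Proof of Theorem \ref{theorem: dark}(a)]
Let $X_p\subseteq\{0,1,*\}^{\Z^d}$ consist of the constant configuration $*$, together with all configurations which carry a point of $X(T_p)$ on one line parallel to the first axis and equal $*$ elsewhere. This is a subshift. The sets corresponding to different lines are disjoint translates of one another. So the only invariant probability measure is the point mass at $*$.

An embedding of $X(T_p)$ into $X(T_q)$ induces an embedding of $X_p$ into $X_q$. Conversely, an equivariant Borel map $\free(X_p)\to\free(X_q)$ restricts to a $\Z$-equivariant map
\[
O([T_p])\longrightarrow\free(X(T_q))\times\Z^{d-1},
\]
where $\Z$ acts trivially on the last factor. Lemma \ref{lemma: rigidity}, with $B'=[T_q]\times\Z^{d-1}$, gives a label preserving Borel map $[T_p]\to[T_q]$. Hence $p\preceq q$.
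\end{proof}

For a general group we replace the odometers by rank one actions with sparse return times.

\begin{proof}[Proof of Theorem \ref{theorem: dark}(b)]
Enumerate $\Gamma$ as $\gamma_1=e,\gamma_2,\dots$. We choose elements $t_a,g_a\in\Gamma$, going through the nonempty words $a$ in order of increasing length. For $|a|=n$ put
\[
K_a=\bigl\{\gamma_i^{-1}g_{a|1}^{\xi_1}\cdots g_{a|n-1}^{\xi_{n-1}}:i\leq n,\ \xi\in\{0,1\}^{n-1}\bigr\},\qquad
\Delta_a=K_a\{g_a,g_a^{-1}\}K_a^{-1}.
\]
We require that the $t_a$ be distinct, that the sets $\Delta_a$ be pairwise disjoint, and that no $\Delta_a$ contain an element $t_b^{-1}t_c$. In particular $e\notin\Delta_a$. Each choice has to avoid only finitely many elements, so this can be done.

For $y,\xi\in2^\N$, with the coordinates of $\xi$ numbered from $1$, let $\pi_n(\xi)=g_{y|1}^{\xi_1}\cdots g_{y|n}^{\xi_n}$. Identify $(\gamma,\xi)$ with $(\gamma',\xi')$ in $\Gamma\times2^\N$ if $\xi$ and $\xi'$ differ in finitely many places and $\gamma\pi_n(\xi)=\gamma'\pi_n(\xi')$ for all large $n$. Let $Z_y$ be the quotient. Left multiplication gives a free action of $\Gamma$ on $Z_y$. Suppose that $\delta[e,\xi]=[e,\xi']$ with $\xi\neq\xi'$, and let $n$ be the last place where they differ. Then $\delta=\pi_n(\xi')\pi_n(\xi)^{-1}$, so
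\begin{equation}\label{equation: return}
\gamma_i^{-1}\delta\gamma_i\in\Delta_{y|n}\qquad\text{for all }i\leq n.
\end{equation}
In particular $\delta\neq e$, so each class meets each set $\{\gamma\}\times2^\N$ at most once. Choosing the representative with the earliest $\gamma$ shows that
\[
Z(B)=\{(b,x):b\in B,\ x\in Z_{y(b)}\}
\]
is a free Borel $\Gamma$ system for every labelled space $B$.

The set of points $(b,[e,\xi])$ meets every orbit. By \eqref{equation: return}, its translates by the $t_a$ are pairwise disjoint. So $Z(B)$ has no invariant probability measure. Put $Z=Z(\Omega)$ and $X_p=Z([T_p])$. Proposition \ref{proposition: trees}(1) gives (1)$\Rightarrow$(2).

For (3)$\Rightarrow$(1), let $\phi\colon X_p\to X_q$ be equivariant and Borel. Give $2^\N$ the uniform product measure, and fix $\omega\in[T_p]$. The $[T_q]$ coordinate of $\phi(\omega,[e,\xi])$ is unchanged by finite modifications of $\xi$. So it is almost everywhere equal to a constant $F(\omega)$, and $F$ is Borel as in Lemma \ref{lemma: rigidity}. Write $y=y(\omega)$ and $y'=y(F(\omega))$.

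There are an index $i$ and a set $A\subseteq2^\N$ of positive measure such that, for $\xi\in A$, the point $\phi(\omega,[e,\xi])$ has the form $(F(\omega),\gamma_i[e,\eta])$. Approximating $A$ by a clopen set shows that, for all large $n$, it contains two points $\xi,\xi'$ which differ only in place $n$. Take such an $n\geq i$, and let $\delta[e,\xi]=[e,\xi']$ in $Z_y$. By equivariance, $\gamma_i^{-1}\delta\gamma_i$ carries a point $[e,\eta]$ of $Z_{y'}$ to another such point. Applying \eqref{equation: return} in both systems gives
\[
\gamma_i^{-1}\delta\gamma_i\in\Delta_{y|n}\cap\Delta_{y'|k}
\]
for some $k$. Hence $y|n=y'|k$. This holds for all large $n$, so $y=y'$. Thus $F$ preserves labels, and $p\preceq q$ by Proposition \ref{proposition: trees}(2).
\end{proof}

\section{Discussion and open questions}\label{section: questions}

\subsection{How much mixing is needed?}
Theorem \ref{theorem: minimal} shows that minimality does nothing to simplify Borel embeddings, whereas the gluing hypotheses of \cite{Ho13,Ho19,CU} reduce them to entropy. It would be interesting to locate the boundary. For systems with non-uniform specification there is an entropy criterion once null sets are discarded \cite{CM}. What is the complexity of Borel conjugacy in this class when nothing is discarded?

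\subsection{Uniquely ergodic subshifts}
Our subshifts in dimension one have many ergodic measures, while those in higher dimensions have only one. Is Borel conjugacy of uniquely ergodic minimal $\Z$ subshifts a complete $\SSS$ equivalence relation? The information would have to be stored entirely in a null set, and our way of making limits harmless does not apply directly there.

\subsection{The smooth setting}
Our diffeomorphisms are far from transitive, and they are built from bump functions. We do not know whether Theorem \ref{theorem: main}(b) holds for transitive diffeomorphisms, or for real analytic ones.

\end{document}
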